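\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\renewcommand{\O}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\tX}{\widetilde X}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}

\title{Seshadri constants and jets at arbitrary points\\ of abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

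\begin{document}
\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

The Seshadri constant of an ample line bundle $L$ is the asymptotic answer to an
interpolation problem: how many sections of $kL$ vanish to order $m$ at a point
$x$? In this paper we give the exact answer on abelian surfaces. We assume
neither that the surface is general nor that the point is.

Let $(X,L)$ be an abelian surface of type $(1,d)$ and Picard number one. Building
on \cite{BSzApp}, Bauer \cite[Theorem 6.1]{Bau} proved that $\eps(L)=\sqrt{2d}$ if
$2d$ is a square, and that otherwise $\eps(L)=2dk_0/\ell_0$, where $(k_0,\ell_0)$
is the primitive solution of $\ell^2-2dk^2=1$. This was extended to principally
polarized surfaces with real multiplication by Bauer and Schmidt \cite{BSch}.
Schmidt \cite{Sch} then gave an algorithm for all abelian surfaces.

Less is known about the numbers $h^0(X,kL\otimes\I_x^m)$ themselves. Unlike the
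Seshadri constant they depend on $x$, since translations do not preserve $kL$.
Bauer and Szemberg gave sufficient conditions for the separation of jets
\cite{BSzPrim}, and in \cite{BSzJets} they pointed out how hard it is to find the
exact number of jets, already for multiples of a principal polarization.
Zahariuc \cite{Zah} showed that general fat points impose the expected number of
conditions on the primitive system of a very general abelian surface. For $m=1$,
Rojas \cite{Roj} and Ito \cite{Ito} computed basepoint-freeness thresholds, and
Alvarado \cite{Alv} related the analogous thresholds for larger $m$ to $\eps(L)$.
Families of curves with points of high multiplicity are constructed in \cite{HMM}.

Our main result, Theorem \ref{main}, describes the dependence on the point. Call
$x$ a \emph{centre of symmetry} of $L$ if $t_x^*L$ is symmetric. There are only
finitely many such points. Let $E$ be the exceptional curve of the blow-up of $X$
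at a point. We show that on every abelian surface, and at every point $x$ which is
not a centre of symmetry,
$$
 h^0(X,L\otimes\I_x^m)=\left\lfloor\frac{\vol\big(2L-(2m+1)E\big)+1}{8}\right\rfloor+j(x),
$$
where the jump $j(x)$ is zero unless $t_x^*L$ lies on one of finitely many
hyperelliptic curves in the Picard variety. If the first term is positive, or if
$X$ is simple, we identify these curves, and the jump along them is exactly $1$.
Theorem \ref{centres} gives the value at the centres of symmetry, where the jump
can be arbitrarily large.

For simple abelian surfaces this is a complete solution. In Theorem \ref{rankone}
we write it out for Picard number one in terms of Pell's equation, and Bauer's
formula appears as its leading term. On a non-simple surface there is, for each
$L$, at most one value of $m$ for which our answer is less explicit. For this $m$
we give a finite list of possible jump curves and compute the jump along each, but
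we do not decide which members of the list occur. We do not treat several points
or higher dimensions.

The main step is a vanishing theorem on the blow-up $Y$ of $X$ (Theorem
\ref{vanishing}). For a line bundle $M$ which is not symmetric, it replaces the
Kawamata--Viehweg hypothesis on $M-K_Y$ by the same hypothesis on
$M-\frac12K_Y$. It follows that if $\eps(L)\ge s+\frac32$, then $L$ separates
$s$-jets outside its centres of symmetry. The constant $\frac32$ is optimal.

The use of the Kummer surface to study Seshadri curves is due to Bauer \cite{Bau},
and Section \ref{sec-neg} is essentially a reformulation of his argument; see also
\cite{BSch} and \cite{RS}. That argument applies to symmetric divisors. To handle
the others we push $M$ forward to a rank two bundle on the Kummer surface. We
study this bundle by the methods of Mukai \cite{Muk84}, Lazarsfeld \cite{Laz86} and
Reider \cite{Rei}. The related problem of the cohomology of a \emph{general} stable
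sheaf on a K3 surface is treated in \cite{CNY}.

\medskip\noindent
\textit{Notation and Conventions.}
The ground field is $\mathbb C$. Line bundles are mostly written additively, and
$\equiv$ is numerical equivalence. Pull-backs under blow-ups are usually omitted
from the notation. A \emph{negative curve} is an irreducible curve of negative
self-intersection, and a \emph{null curve} of a nef class is an irreducible curve
orthogonal to it. The maximum of the empty set is $0$. We refer to \cite{PAG} for
volumes, Zariski decompositions and vanishing theorems, and to \cite{Huy} for K3
surfaces.

\section{Negative curves on the blow-up}\label{sec-neg}

Let $X$ be an abelian surface, with halfperiods $z_0=0,z_1,\dots,z_{15}$. Let
$f:Y\to X$ be the blow-up of the origin, with exceptional curve $E=E_0$, and let
$\tX\to Y$ be the blow-up of $z_1,\dots,z_{15}$, with exceptional curves
$E_1,\dots,E_{15}$. The involution $-1$ lifts to $Y$ and $\tX$. We denote it
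always by $\iota$, and we call a line bundle \emph{symmetric} if it is isomorphic
to its pull-back under $\iota$. Let $\pi:\tX\to K=\tX/\iota$ be the map onto the
smooth Kummer surface. For a line bundle $A$ on $K$ we write
\begin{equation}\label{coeff}
 \pi^*A\equiv A_Y-\sum_{j=1}^{15}a_jE_j ,\qquad A_Y\in\NS(Y).
\end{equation}
The map $\pi^*$ doubles intersection numbers, and $A$ is determined by the class
of $\pi^*A$. A class on $\tX$ \emph{descends} if it is of this form.

\begin{lemma}\label{parity}
Let $N\in\NS(X)$. The class $N-\sum_{j=0}^{15}a_jE_j$ descends if and only if
$z_j\mapsto a_j \bmod 2$ is a polynomial of degree $\le2$ on
$X[2]\cong\mathbb F_2^4$ with polar form $c_1(N)\bmod 2$. If it descends and at
most three of the $a_j$ are odd, then it is divisible by $2$ in $\NS(\tX)$.
\end{lemma}

\begin{proof}
On a linearized symmetric line bundle of class $N$, the involution acts on the
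fibre over $z_j$ by a sign $(-1)^{q(z_j)}$. The functions $q$ that occur are
exactly the polynomials in the statement \cite[\S\S4.6, 4.7]{BL}. A linearized
line bundle on $\tX$ comes from $K$ if and only if $\iota$ acts trivially on its
fibres along every $E_j$, and $\iota$ acts by $-1$ on $\O(-E_j)|_{E_j}$. This gives
the first assertion. The second holds because a non-zero polynomial of degree
$\le2$ on $\mathbb F_2^4$ is non-zero at four points at least.
\end{proof}

We call $e\in\NS(Y)$ a \emph{$(-1)$-class} if $e^2=-1$. Since $K_Y=E$, the number
$e\cdot E$ is then odd.

\begin{proposition}\label{negative}
{\rm(a)} If $e$ is a $(-1)$-class, then $e$ or $-e$ is pseudoeffective.

{\rm(b)} Let $C\subset Y$ be a negative curve. Then $\iota(C)=C$, and the proper
transform of $C$ maps onto a smooth rational curve $R\subset K$. There is a
$(-1)$-class $e$ such that one of the following holds:
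\begin{itemize}
\item[\rm(I)] $\pi^*R\equiv e-E_a-E_b-E_c$ with distinct $a,b,c\ge1$, and
$e-E\notin2\NS(Y)$. Here $C\equiv e$.
\item[\rm(II)] $\pi^*R\equiv2e$, and $e-E\in2\NS(Y)$. Here $C\equiv2e$, unless
$C=E$.
\end{itemize}
\end{proposition}

We say that $C$ is of \emph{type I} or \emph{type II} accordingly, and that $e$ is
the $(-1)$-class of $C$.

\begin{proof}
(a) The class $2e$ descends to a class of square $-2$. By Riemann--Roch, this
class or its negative is effective.

(b) This is clear for $C=E$, so let $C\ne E$. As $\iota$ acts trivially on
$\NS(Y)$, we have $\iota(C)=C$. The proper transform of $C$ is therefore $\pi^*R$
for a negative curve $R$, which must be smooth and rational with $R^2=-2$. With
$a_j=\mult_{z_j}C$ we get $\sum_{j\ge1}a_j^2=C^2+4\le3$. By Lemma \ref{parity}
there are two possibilities.

In the first, three of $a_1,\dots,a_{15}$ equal $1$ and $C\cdot E$ is odd. Then
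$C^2=-1$. A polynomial which is non-zero at exactly four points is not affine, so
the class of $f(C)$ is not divisible by $2$. This is case (I).

In the second, $a_1=\dots=a_{15}=0$ and $C\equiv2e$ with $e^2=-1$. Write
$e=N-\ell E$, so that $N^2=\ell^2-1$ is divisible by $8$. Suppose that
$N\notin2\NS(X)$. Then $c_1(N)\bmod2$ has rank two, so in suitable coordinates it
is the polar form of $(1+x_1)(1+x_2)$. Hence some class $e-E_a-E_b-E_c$ descends,
and it is effective by Riemann--Roch. Thus $e$ is effective. An effective divisor
of class $e$ contains $C$, so $-e$ is effective too, which is absurd. So we are in
case (II).
\end{proof}

Let $e,e'$ be the $(-1)$-classes of two distinct negative curves. They span a
negative definite lattice only if $e\cdot e'=0$. If one of the curves is of type
II, then $e\cdot e'$ is odd. Since $\NS(X)$ has rank at most four, we obtain:

\begin{corollary}\label{zariski}
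Let $D\in\NS(Y)$ be pseudoeffective. Let $C_1,\dots,C_t$ be the irreducible curves
with $D\cdot C_i<0$, and let $e_1,\dots,e_t$ be their $(-1)$-classes. The $C_i$ are
pairwise disjoint and $t\le4$. If one of them is of type II, then $t=1$. The
Zariski decomposition of $D$ is
$$
 D=P+\sum_{i=1}^t b_ie_i ,\qquad b_i=-D\cdot e_i .
$$
In particular $P$ is an integral class, and $\vol(D)=P^2=D^2+\sum b_i^2$.
\end{corollary}

\section{Rank two bundles on the Kummer surface}

Let $J$ be a connected component of $\Pic(Y)$. With a symmetric line bundle as
origin, $J$ is an abelian surface on which $\iota^*$ acts as $-1$. Let
$J^\circ\subset J$ be the complement of the sixteen symmetric line bundles. We call
an irreducible curve $\Theta\subset J$ \emph{hyperelliptic} if it is invariant under
$\iota^*$ and the quotient is rational; genus one is allowed. Such a curve contains
a symmetric line bundle, because $\PP^1$ is simply connected.

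Throughout this section let $M\in J^\circ$. We put
$$
 D=2M-E,\qquad V=V_M=\pi_*M,\qquad B=\det V .
$$
By Riemann--Roch, $D^2=8\chi(M)-1$. The ramification divisor of $\pi$ is
$K_{\tX}=\sum_{j=0}^{15}E_j$, and there is the standard exact sequence
\begin{equation}\label{pullback}
 0\to\iota^*M-K_{\tX}\to\pi^*V\to M\to0 .
\end{equation}
From this and from $H^i(K,V)=H^i(Y,M)$ one finds
\begin{equation}\label{chern}
 \pi^*B\equiv D-\sum_{j=1}^{15}E_j,\qquad B^2=4\chi(M)-8,\qquad c_2(V)=\chi(M).
\end{equation}
For a torsion-free sheaf $F$ of rank $r$ on $K$, let
$\Delta(F)=2rc_2(F)-(r-1)c_1(F)^2$. Thus $\Delta(V)=8$. Riemann--Roch and Serre
duality give Mukai's inequality
\begin{equation}\label{mukai}
 \chi(F,F)=2r^2-\Delta(F)\le2\qquad\mbox{if $F$ is simple.}
\end{equation}
In rank two it reads $\Delta(F)\ge6$.

\begin{lemma}\label{sub}
Let $A\subset V$ be an invertible subsheaf. Then $\gamma=D-2A_Y$ is
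pseudoeffective. If $A$ is saturated, then $\gamma^2\ge-1$. If moreover
$\gamma^2=-1$, then $V/A$ is a line bundle and the $a_j$ in \eqref{coeff} lie in
$\{0,1\}$.
\end{lemma}

\begin{proof}
We may assume that $A$ is saturated. Then $V/A=\I_Z\otimes(B-A)$ with $Z$ finite,
and $(B-2A)^2=4\,{\rm length}(Z)-8$. Pulling back to $\tX$ gives
$$
 \gamma^2=8\,{\rm length}(Z)-16+\sum_{j=1}^{15}(1-2a_j)^2\ge-1 ,
$$
and the assertion about equality follows.

By adjunction $M-\pi^*A$ is effective. It is not symmetric, so it cannot be
represented by a divisor supported on the exceptional curves. Hence $\gamma$ has
positive intersection with ample classes from $X$. So $\gamma$ is pseudoeffective:
if $\gamma^2\ge0$ this is clear, and if $\gamma^2=-1$ it follows from Proposition
\ref{negative}(a).
\end{proof}

Let $h\in\NS(Y)$ be nef and big. We define the slope of a torsion-free sheaf $F$ on
$K$ as $h\cdot\pi^*c_1(F)/\operatorname{rank}F$. This is the slope with respect to a
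nef and big $\Q$-divisor on $K$, and the usual formalism applies (see \cite{GKP}).
Every torsion-free sheaf has a filtration with stable torsion-free factors of
non-increasing slopes. A non-zero map between stable sheaves of equal slope is
injective, and stable sheaves are simple.

\begin{corollary}\label{stable}
The bundle $V$ is $h$-semistable. If it is not $h$-stable, then $h$ has a null
curve of type II, with $(-1)$-class $e$, and $V$ has a line subbundle $A$ with
$D-2A_Y=e$.
\end{corollary}

\begin{proof}
For a saturated invertible subsheaf $A$ we have $h\cdot\gamma\ge0$. Suppose that
$h\cdot\gamma=0$. By the Hodge index theorem the positive part of $\gamma$
vanishes. As $\gamma\neq0$ and $\gamma^2\ge-1$, Corollary \ref{zariski} shows that
$\gamma$ is the $(-1)$-class of a null curve. This curve is of type II because
$\gamma-E\in2\NS(Y)$.
\end{proof}

The next two lemmas will produce the jump curves. For coherent sheaves $F,G$ on
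$K$, let $\Sigma(F,G)$ be the set of $M\in J^\circ$ for which there is an exact
sequence $0\to F\to V_M\to G\to0$.

\begin{lemma}\label{ext}
The classes in $\Ext^1(G,F)$ whose middle term is some $V_M$, $M\in J^\circ$, form
a Zariski open set. The set $\Sigma(F,G)$ is empty, or a pair $\{M,\iota^*M\}$, or
dense in a hyperelliptic curve.
\end{lemma}

\begin{proof}
If $Q\in\Pic^0(\tX)$ is non-trivial, then $K_{\tX}+Q$ has no cohomology. By
\eqref{pullback} the natural maps
$$
 \Ext^i(M,M)\to\Ext^i(\pi^*V_M,M)=\Ext^i(V_M,V_M)
$$
are therefore isomorphisms. The same sequence shows that for $M'\in J$ we have
$\Hom(V_M,V_{M'})=0$ unless $M'$ is $M$ or $\iota^*M$. So $M\mapsto V_M$ induces an
injective \'etale map from $J^\circ/\iota$ to the moduli space of simple sheaves on
$K$ \cite{Muk84}. Such a map is an open immersion, and the first assertion
follows.

It also follows that $\Sigma(F,G)/\iota$ is the image of an open subset of an
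affine space under a morphism. The Kummer surface $J/\iota$ is not unirational, so
this image is empty, a point, or dense in a rational curve. The preimage of a
rational curve is irreducible, as $J$ contains no rational curves.
\end{proof}

\begin{lemma}\label{det}
Let $\mathcal F\ne0$ be a coherent sheaf on $X$ with $\chi(\mathcal F)=0$ and
$H^2(\mathcal F\otimes Q)=0$ for all $Q\in\Pic^0(X)$. Then the closed set of those
$Q$ with $H^0(\mathcal F\otimes Q)\ne0$ is non-empty and has no isolated points.
\end{lemma}

\begin{proof}
Locally on $\Pic^0(X)$ the cohomology is computed by a square matrix, and the set
is defined by its determinant. If the set were empty, the Fourier--Mukai transform
of $\mathcal F$ would be zero. But this transform is an equivalence \cite{Muk81}.
\end{proof}

We now restrict $M$ to a negative curve $C\neq E$. By adjunction,
\begin{equation}\label{chiC}
 \chi(M|_C)=\tfrac12(D\cdot C-C^2).
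\end{equation}

\begin{proposition}\label{restrict}
Let $C\ne E$ be a negative curve on $Y$.

{\rm(a)} If $\chi(M|_C)<0$, then $H^0(M|_C)=0$.

{\rm(b)} If $C_1,\dots,C_t$ are pairwise disjoint curves of type I with
$\chi(M|_{C_i})=0$, then $\sum_ih^0(M|_{C_i})\le1$.

{\rm(c)} If $C$ is of type I and $\chi(M|_C)=0$, then the $M'\in J$ with
$H^0(M'|_C)\ne0$ form a hyperelliptic curve.
\end{proposition}

\begin{proof}
The curve $C$ is isomorphic to its proper transform $\pi^*R$, so
$H^i(M|_C)=H^i(V|_R)$. Write $V|_R=\O_R(a)\oplus\O_R(b)$ with $a\ge b$. We claim
that
\begin{equation}\label{balanced}
 a-b\le2 .
\end{equation}
Take an ample class $H$ on $Y$ and put $h=H+(H\cdot e)e$. This class is nef and
big, and $C$ is its only null curve. If $V$ is not $h$-stable, then the subbundle
$A$ of Corollary \ref{stable} satisfies $(B-2A)\cdot R=-1$, so that $a-b=1$. If $V$
is $h$-stable, consider the vector bundle
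$$
 F=\ker\big(V\to\O_R(b)\big).
$$
It has the same slope as $V$, so it is stable too. From $c_1(F)=B-R$ and
$c_2(F)=c_2(V)-a$ we get $\Delta(F)=10-2(a-b)$, and \eqref{balanced} follows from
\eqref{mukai}.

(a) Here $a+b\le-3$, so $a<0$ by \eqref{balanced}.

(b) By \eqref{balanced}, $V|_{R_i}$ is $\O(-1)^{\oplus2}$ or $\O\oplus\O(-2)$.
Suppose that the second case occurs for $i=1$ and $i=2$. By Corollary
\ref{stable}, $V$ is stable for $h=H+(H\cdot e_1)e_1+(H\cdot e_2)e_2$. Then the
kernel of $V\to\O_{R_1}(-2)\oplus\O_{R_2}(-2)$ is stable with $\Delta=4$, which
contradicts \eqref{mukai}.

(c) Let $\Theta$ be the set in question. For $M'\in\Theta\cap J^\circ$ the bundle
$F=\ker(V_{M'}\to\O_R(-2))$ is stable with $\Delta(F)=6$, and its Chern classes do
not depend on $M'$. Two such bundles satisfy $\chi(F,F')=2$, so there is a non-zero
map from one to the other. It is injective by stability, and it is an isomorphism
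because the determinants agree. Hence
$\Theta\cap J^\circ\subset\Sigma(F,\O_R(-2))$ for a single $F$. By Lemma \ref{det},
applied to $f_*(M|_C)$, the set $\Theta$ is non-empty and has no isolated points.
Now apply Lemma \ref{ext}.
\end{proof}

\section{A vanishing theorem}

The following theorem contains, for $t=0$, the statement that a non-symmetric line
bundle $M$ on $Y$ has no higher cohomology if $M-\frac12K_Y$ is nef. Indeed, in
that case $D=2M-E$ has odd intersection with every $(-1)$-class, and
$D^2=8\chi(M)-1$ is positive. So $\chi(M)\ge1$, and $D$ is big and has no null
curves.

\begin{theorem}\label{vanishing}
Let $M$ be a non-symmetric line bundle on $Y$ with $\chi(M)\ge1$. Let
$h\in\NS(Y)$ be nef and big, and let $C_1,\dots,C_t$ be its null curves, with
$(-1)$-classes $e_1,\dots,e_t$. Suppose that
$$
 2M-E\equiv h-u_1-\dots-u_t ,
$$
where $u_i=e_i$ if $C_i$ is of type I, and $u_i=\pm e_i$ if $C_i$ is of type II.
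Then $H^1(Y,M)=H^2(Y,M)=0$.
\end{theorem}

\begin{proof}
The bundle $V$ is $h$-semistable of slope $h^2/2>0$. Hence
$H^2(V)=\Hom(V,\O_K)^*=0$. Suppose that $H^1(V)\ne0$. By Serre duality there is a
non-split extension
\begin{equation}\label{U}
 0\to\O_K\to U\to V\to0 .
\end{equation}
From \eqref{chern} we get $\chi(U,U)=2+2\chi(M)>2$, so $U$ is not stable. Choose a
filtration of $U$ with stable torsion-free factors of non-increasing slopes. It has
two or three factors, and by \eqref{U} their slopes lie between $0$ and $h^2/2$.

Put $u_{t+j}=E_j$ for $1\le j\le15$. The classes $u_1,\dots,u_{t+15}$ are pairwise
orthogonal of square $-1$. So $\NS(\tX)=\Lambda\oplus\bigoplus_j\Z u_j$, where
$\Lambda$ is their orthogonal complement, and
$$
 \pi^*B\equiv h-\sum_{j=1}^{t+15}u_j .
$$
This class is congruent to $K_{\tX}$ modulo $2$, so
\begin{equation}\label{char}
 h\cdot G-G^2\ \mbox{ is even for all }G\in\Lambda .
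\end{equation}
For a factor $\I_Z\otimes\Gamma$ of rank one, write
$\pi^*\Gamma\equiv G-\sum c_ju_j$ with $G\in\Lambda$. Its slope is $h\cdot G$, and
the Hodge index theorem gives
\begin{equation}\label{hodge}
 2G^2\le\frac{2(h\cdot G)^2}{h^2}\le h\cdot G .
\end{equation}
The outer terms are equal only if $G=0$ or $G=h/2$. We claim:
\begin{equation}\label{claim}
 \mbox{the last factor has rank one, with $G=0$ and all $c_j\in\{0,1\}$.}
\end{equation}

\emph{Case 1.} Suppose that there are three factors $\I_{Z_i}\otimes\Gamma_i$, with
data $G_i$ and $c_{ij}$. Then $\sum_iG_i=h$, and $\sum_ic_{ij}=1$ for every $j$. By
Riemann--Roch,
$$
 \chi(M)+2=\chi(U)\le\sum_i\chi(\Gamma_i)
 =6+\frac14\sum_i\Big(G_i^2-\sum_jc_{ij}^2\Big).
$$
As $8\chi(M)=h^2-t+1$, this can be rewritten as
$$
 \sum_{i=1}^3\big(h\cdot G_i-2G_i^2\big)
 +2\sum_{j=1}^{t+15}\Big(\sum_ic_{ij}^2-1\Big)\le1-t .
$$
All the brackets are non-negative integers. So $\sum_ic_{ij}^2=1$ for every $j$,
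which forces $c_{ij}\in\{0,1\}$. Also, at least two of the $G_i$ lie in
$\{0,h/2\}$. Since $\sum G_i=h$, and the slopes are non-increasing and at most
$h^2/2$, we get $(G_1,G_2,G_3)=(h/2,h/2,0)$. This proves \eqref{claim}.

\emph{Case 2.} Suppose that the factors are, in some order, a sheaf $F$ of rank two
and a sheaf $\I_Z\otimes\Gamma$. Comparing Chern classes gives
$$
 6\le\Delta(F)=8-2B\cdot\Gamma+3\Gamma^2-4\,{\rm length}(Z).
$$
Pulling back to $\tX$, we obtain
\begin{equation}\label{w}
 w+\sum_j(3c_j^2-2c_j)\le4,\qquad\mbox{where } w=2h\cdot G-3G^2 .
\end{equation}
The term $3c^2-2c$ is $0$ for $c=0$, is $1$ for $c=1$, and is at least $5$ for all
other integers.

Assume that $G\ne0$. Then $w\ge2$, by \eqref{char} and \eqref{hodge}:
\begin{itemize}
\item if $G^2\ge2$, then $w\ge G^2\ge2$;
\item if $G^2=1$, then $h\cdot G\ge3$, so $w\ge3$;
\item if $G^2=0$, then $h\cdot G$ is positive and even, so $w\ge4$;
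\item if $G^2<0$, then $w\ge3$.
\end{itemize}
So at most two of the $c_j$ are non-zero, and $\pi^*\Gamma$ has odd degree on at
most three of $E_0,\dots,E_{15}$. By Lemma \ref{parity}, $G=2G'$ with
$G'\in\Lambda$. Then $w=4(h\cdot G'-3G'^2)$ is divisible by $8$, by \eqref{char}.
This contradicts $2\le w\le4$.

Hence $G=0$, and \eqref{w} gives $c_j\in\{0,1\}$. As $U$ has positive slope, the
factor of slope zero comes last. So \eqref{claim} holds in this case too.

\smallskip
Consider now the composite $\O_K\to U\to\I_Z\otimes\Gamma$ into the last factor. It
is non-zero, since $V$ has no quotient of slope zero. So $\Gamma$ is effective and
$h\cdot\pi^*\Gamma=0$. This means that
$$
 \Gamma=\sum_{i=1}^t r_iR_i+\sum_{j=1}^{15}s_j\,\pi(E_j),\qquad r_i,s_j\ge0 .
$$
We compare the coefficients of $u_i$. For type I we get $r_i=-c_i$, and for type II
we get $2r_i=\pm c_i$. In both cases $r_i=0$. Then $2s_j=-c_{t+j}$, so $s_j=0$.
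Thus $\Gamma=\O_K$ and $Z$ is empty, and \eqref{U} splits. This is a contradiction.
\end{proof}

For an ample line bundle $L$ on $X$, a point $x$ and $m\ge0$, we have
\begin{equation}\label{translate}
 H^i(X,L\otimes\I_x^m)=H^i(Y,M),\qquad\mbox{where } M=f^*t_x^*L-mE .
\end{equation}
The bundle $M$ is symmetric if and only if $x$ is a centre of symmetry of $L$.
Taking $m=s+1$ we find:

\begin{corollary}\label{jets}
If $\eps(L)\ge s+\frac32$, then $L$ separates $s$-jets at every point which is not
a centre of symmetry of $L$.
\end{corollary}

\section{Multiple points away from the centres of symmetry}

Fix an ample line bundle $L$ on $X$ and an integer $m\ge0$. Put
$$
 D=2L-(2m+1)E,\qquad v=\left\lfloor\frac{\vol(D)+1}8\right\rfloor .
$$
Via $N\mapsto f^*N-mE$ we identify the component $\Pic^L(X)$ of $\Pic(X)$ with a
component $J$ of $\Pic(Y)$. The map $X\to\Pic^L(X)$, $x\mapsto t_x^*L$, is finite
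and surjective.

If $D$ is pseudoeffective, we write $D=P+\sum_{i=1}^tb_ie_i$ as in Corollary
\ref{zariski}. The $b_i$ are odd, and $E$ is not among the $C_i$ because
$D\cdot E>0$. Since $t\le4$, we have
\begin{equation}\label{v}
 v=\frac{P^2+1-t}8=\chi(L\otimes\I_x^m)+\sum_{i=1}^t\frac{b_i^2-1}8 .
\end{equation}

\begin{theorem}\label{main}
Let $X$ be any abelian surface. There are finitely many hyperelliptic curves
$\Theta_i\subset\Pic^L(X)$ and positive integers $\mu_i$ such that
$$
 h^0(X,L\otimes\I_x^m)=v+\max\{\,\mu_i\mid t_x^*L\in\Theta_i\,\}
$$
for every point $x$ which is not a centre of symmetry of $L$. They are as follows.

{\rm(a)} If $D$ is nef, or is not pseudoeffective, then there are no curves
$\Theta_i$.

{\rm(b)} If $v\ge1$, then there is one curve for each $C_i$ of type I, namely
$$
 \Theta_i=\Big\{N\in\Pic^L(X)\ \Big|\
 H^0\Big(C_i,\big(f^*N-mE-\tfrac{b_i-1}2C_i\big)\big|_{C_i}\Big)\ne0\Big\},
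$$
and $\mu_i=1$. Two of these curves can meet only in symmetric line bundles.

{\rm(c)} Suppose that $D$ is pseudoeffective and $v=0$. Then $m$ is the largest
integer for which $D$ is pseudoeffective. If $X$ is simple, then $P=0$.

If $P=0$, then $t=1$ and $C_1$ is of type II. In this case there is one curve, with
$\mu_1=1$, if $4$ divides $b_1-1$, and there is none otherwise.

If $P\ne0$, then the curves and the integers are those of Proposition
\ref{boundary}.
\end{theorem}

We begin with the situation of (c). Let $\mathcal A$ be the set of effective line
bundles $A$ on $K$ such that $D-2A_Y$ is a pseudoeffective $(-1)$-class and all
$a_j$ in \eqref{coeff} lie in $\{0,1\}$. This set is finite, because the classes
$A_Y$ are effective of bounded degree. For $A\in\mathcal A$ let $\Theta_A$ be the
closure of $\Sigma(A,B-A)$ in $J$, and put
$$
 \mu(A)=h^0(K,A)+h^0(K,B-2A).
$$
Both terms are computed in Section \ref{sec-centres}.

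\begin{proposition}\label{boundary}
Suppose that $D$ is pseudoeffective and $v=0$. Then each $\Theta_A$ is empty or a
hyperelliptic curve, and for all $M\in J^\circ$
$$
 h^0(M)=\max\{\,\mu(A)\mid A\in\mathcal A,\ M\in\Theta_A\,\}.
$$
\end{proposition}

\begin{proof}
Let $A\in\mathcal A$ and $M\in\Sigma(A,B-A)$, and put $r=h^0(B-2A)$. Since
$H^1(\O_K)=0$, we have $\dim\Hom(A,V_M)=r+1$. So the classes in $\Ext^1(B-A,A)$
with middle term $V_M$ form a cone of dimension at most $r+1$. On the other hand
$(B-2A)^2=-8$, and Riemann--Roch gives $\dim\Ext^1(B-A,A)\ge r+2$. By the openness
in Lemma \ref{ext}, the set $\Sigma(A,B-A)$ is not a single pair. Hence $\Theta_A$
is a hyperelliptic curve.

Now let $M\in J^\circ$ be arbitrary. The saturation of a non-zero section
$\O_K\to V_M$ is an effective line bundle $A$. By Lemma \ref{sub} and \eqref{v},
the class $\gamma=D-2A_Y$ satisfies
$$
 -1\le\gamma^2\le\vol(\gamma)\le\vol(D)=t-1\le3 .
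$$
Also $\gamma^2+1=8\chi(M-A_Y)$ is divisible by $8$. So $\gamma^2=-1$, and Lemma
\ref{sub} shows that $A\in\mathcal A$ and $M\in\Sigma(A,B-A)$. Therefore
$\PP H^0(V_M)$ is covered by the images of the finite morphisms
$$
 \PP H^0(A)\times\PP\Hom(A,V_M)\to\PP H^0(V_M),
$$
taken over the $A\in\mathcal A$ with $M\in\Sigma(A,B-A)$. Comparing dimensions, we
see that $h^0(M)$ is the maximum of $\mu(A)$ over these $A$. By semicontinuity
$h^0\ge\mu(A)$ on all of $\Theta_A$, so the maximum does not change when we pass
to the closures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M\in J^\circ$ be as in \eqref{translate}.

(a) If $M$ has a section, then $D$ is pseudoeffective, by Lemma \ref{sub} with
$A=\O_K$. If $D$ is nef, then $v\geq1$ and we are in the case $t=0$ of (b).

(b) By \eqref{v}, $P$ is big. Its null curves are exactly the $C_i$. Indeed, any
other null curve would be disjoint from them, hence orthogonal to $D$, whereas $D$
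has odd intersection with all $(-1)$-classes.

By \eqref{chiC}, $\chi(M|_{C_i})$ equals $(1-b_i)/2$ for type I and $2-b_i$ for
type II. So if $b_i\ge3$, then $h^0(M)=h^0(M-C_i)$ by Proposition
\ref{restrict}(a). The bundle $M-C_i$ is again not symmetric, and passing to it
lowers $b_i$ by $2$ for type I and by $4$ for type II. Repeating this, we reach a
non-symmetric $M'$ with $h^0(M')=h^0(M)$ and
$$
 2M'-E\equiv P+\sum_i\pm e_i ,
$$
where the sign is $+$ for the curves of type I.

Let $M''$ be $M'$ minus the sum of the $C_i$ of type I. Then $\chi(M'')=v\ge1$ by
\eqref{v}, and Theorem \ref{vanishing} applies to $M''$ with $h=P$. The restriction
sequence therefore gives
$$
 h^0(M)=v+\sum_{C_i\text{ of type I}}h^0(M'|_{C_i}).
$$
For these curves $\chi(M'|_{C_i})=0$, and the assertion follows from Proposition
\ref{restrict}(b) and (c).

(c) Here $P^2=t-1$, so $t\ge1$. Suppose that $D-2E$ is pseudoeffective. Then
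$2P\cdot E\le P\cdot D=t-1$. The class $E'=E+\sum(E\cdot e_i)e_i$ satisfies
$E'^2\ge t-1$, so the Hodge index theorem gives $P\cdot E=P\cdot E'\ge t-1$. It
follows that $t=1$ and $P\cdot E=0$. Then $2P\cdot L=P\cdot D=0$, so $P=0$ and
$D=b_1e_1$. But now a nef class whose only null curve is $C_1$ is negative on
$D-2E$. This contradiction shows that $m$ is maximal.

If $P\ne0$, then $P-e_2-\dots-e_t$ is a non-zero isotropic class in $e_1^\perp$. By
Witt's cancellation theorem, $e_1^\perp$ is isometric over $\Q$ to
$E^\perp=\NS(X)$. So $X$ carries a non-zero class of square zero, and it is not
simple.

It remains to evaluate Proposition \ref{boundary} for $P=0$. Then $t=1$ and
$D=b_1e_1$. Since $D-E\in2\NS(Y)$, the curve $C_1$ is of type II. Let
$A\in\mathcal A$. Intersecting with a nef class whose only null curve is $C_1$
shows that $A_Y\equiv nC_1$ for an integer $n\ge0$. As $D-2A_Y=(b_1-4n)e_1$ is a
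pseudoeffective $(-1)$-class, we get $b_1=4n+1$. As $A$ is effective with
$a_j\in\{0,1\}$, we get $A=nR_1$. So $\mathcal A$ is empty unless $b_1=4n+1$, and
then $\mathcal A=\{nR_1\}$.

In the latter case $\mu(A)=1$, because $(B-2A)_Y=e_1$ is not effective. To see that
$\Theta_A$ is non-empty, note that $2(M-nC_1)-E\equiv e_1$. So
$f_*(M-nC_1)=N\otimes\I_0^{m'}$, with $N$ of positive degree and $m'\ge0$, and this
sheaf has Euler characteristic zero. By Lemma \ref{det}, infinitely many $M\in J$
are effective.
\end{proof}

\begin{corollary}
An ample line bundle on an abelian surface separates $s$-jets at every point if and
only if it does so at its centres of symmetry.
\end{corollary}

\begin{proof}
Let $m=s+1$, and suppose that $h^0(L\otimes\I_x^m)=\chi(L\otimes\I_x^m)$ at all
centres of symmetry. By semicontinuity this number is $v$. A curve $\Theta_i$ would
contain a symmetric line bundle, and there $h^0\ge v+1$, again by semicontinuity.
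So there are no such curves.
\end{proof}

\section{Multiple points at the centres of symmetry}\label{sec-centres}

At a centre of symmetry the bundle $V$ splits, and the problem is one about line
bundles on $K$. Let $A$ be a line bundle on $K$ whose coefficients $a_j$ in
\eqref{coeff} lie in $\{0,1\}$. A coefficient $a_j=-1$ may also be allowed. In that
case $A\cdot\pi(E_j)=-1$, so subtracting $\pi(E_j)$ changes $a_j$ to $1$ and
preserves $h^0$.

Suppose that $A_Y$ is pseudoeffective, with Zariski decomposition
$A_Y=P+\sum b_ie_i$. Let $S$ be the set consisting of
\begin{itemize}
\item the classes $E_j$, $1\le j\le15$, for which $a_j+\sum_ib_i\mult_{z_j}C_i$ is
odd, and
\item the class $e_i$, if $C_i$ is of type II and $b_i$ is odd.
\end{itemize}
Put $\tau=\#S$.

\begin{theorem}\label{centres}
Let $x$ be a centre of symmetry of an ample line bundle $L$. Let $q$ be the
quadratic form on $X[2]$ given by the signs of $t_x^*L$, normalized by $q(0)=0$.
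For $n\ge0$ define a line bundle $A_n$ on $K$ by
$$
 \pi^*A_n\equiv L-nE-\sum_{j\ge1,\ q(z_j)+n\text{ odd}}E_j .
$$
Then
$$
 h^0(X,L\otimes\I_x^m)=h^0(A_m)+h^0(A_{m+1}).
$$
For any $A$ as above we have $h^0(A)=0$ if $A_Y$ is not pseudoeffective. Otherwise:

{\rm(a)} If $P^2>0$, then $h^0(A)=2+\frac14(P^2-\tau)$.

{\rm(b)} If $P=0$, then $h^0(A)=1$ for $\tau=0$, and $h^0(A)=0$ for $\tau>0$.

{\rm(c)} Let $P=c\varphi$, where $c>0$ and $\varphi$ is primitive with
$\varphi^2=0$. If $S$ can be partitioned into quadruples $T$ such that each class
$\varphi-\sum_{u\in T}u$ descends, then
$h^0(A)=\max\{0,1+\frac c2-\frac\tau8\}$. If not, then $h^0(A)=0$.
\end{theorem}

The condition in (c) is decided by Lemma \ref{parity}.

\begin{proof}
The space $H^0(A_n)$ consists of the sections of $t_x^*L$ which have the parity of
$n$ and vanish to order at least $n$ at the origin. This gives the first formula.

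If $A$ is effective, then so is $A_Y$. Let then $A_Y$ be pseudoeffective. As long
as $A_Y\cdot C_i<0$ we have $A\cdot R_i<0$, so subtracting $R_i$ preserves $h^0$.
After each such step we change any coefficient $a_j=-1$ to $1$, as above. We end
with a line bundle $A'$ such that
$$
 h^0(A')=h^0(A),\qquad \pi^*A'\equiv P-\sum_{u\in S}u .
$$
For $u\in S$ there is a smooth rational curve $R_u$ with $\pi^*R_u\equiv2u$, and
these curves are pairwise disjoint. Thus $A'\equiv P_K-\frac12\sum R_u$, where
$P_K$ is the nef $\Q$-class with $\pi^*P_K=P$. Assertion (b) is now clear.

(a) By the Kawamata--Viehweg theorem, $A'+\sum R_u$ has no higher cohomology. It
has degree $-1$ on each $R_u$, so it has the same cohomology as $A'$. Now apply
Riemann--Roch.

(c) By Lemma \ref{parity}, $2\varphi$ descends to a primitive class $\Phi$. This
class is nef of square zero, so $|\Phi|$ is an elliptic pencil. If $A'$ is
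effective, then $2A'+\sum R_u\in|c\Phi|$ is a sum of fibres. The $R_u$ are then
exactly the components of odd multiplicity of certain fibres. As they are disjoint
smooth rational curves, these fibres have Kodaira type ${\rm I}_n^*$,
${\rm II}^*$, ${\rm III}^*$ or ${\rm IV}^*$. Each of these types has four
components of odd multiplicity, and we obtain a partition of the required kind.

Conversely, suppose that such a partition is given. The class
$\varphi-\sum_{u\in T}u$ descends to a class of square $-2$, which contains an
effective divisor $Z_T$. The divisors $2Z_T+\sum_{u\in T}R_u$ are distinct fibres,
and
$$
 A'\equiv\sum_TZ_T+\Big(\frac c2-\frac\tau8\Big)\Phi .
$$
The coefficient of $\Phi$ is an integer, as $\Phi$ is primitive. Since $\sum Z_T$
contains no whole fibre, the formula follows by pushing forward to $\PP^1$.
\end{proof}

\section{Abelian surfaces of Picard number one}

We now specialize to the surfaces of \cite[Theorem 6.1]{Bau}.

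\begin{theorem}\label{rankone}
Let $(X,L)$ be an abelian surface of type $(1,d)$ with $\NS(X)=\Z L$. Let $k\ge1$
and $m\ge0$, and let $x$ be any point which is not a centre of symmetry of $kL$.
Put
$$
 h(x)=h^0(X,kL\otimes\I_x^m),\qquad \chi=dk^2-\binom{m+1}2 .
$$

{\rm(a)} If $2d$ is a square, then $h(x)=\max\{0,\chi\}$.

{\rm(b)} Otherwise let $(k_0,\ell_0)$ be the primitive solution of Pell's equation
for $2d$, so that $\ell_0^2-2dk_0^2=1$, and put
$$
 \alpha=2k\ell_0-(2m+1)k_0,\qquad\beta=(2m+1)\ell_0-4dkk_0 .
$$
Then $\beta$ is odd, and
$$
 h(x)=\begin{cases}
 \chi&\mbox{if }\beta<0,\\
 \frac14d\alpha^2+j(x)&\mbox{if }\beta>0\mbox{ and }\alpha\ge0,\\
 0&\mbox{if }\alpha<0 .
 \end{cases}
$$
If $k_0$ is odd, or if $\alpha=0$ and $4$ divides $\beta-1$, then there is a
hyperelliptic curve $\Theta\subset\Pic^{kL}(X)$ such that $j(x)=1$ when
$t_x^*(kL)\in\Theta$, and $j(x)=0$ otherwise. In all other cases $j(x)=0$.
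\end{theorem}

\begin{proof}
Let $D=2kL-(2m+1)E$, so that $D^2=8\chi-1$.

(a) The only $(-1)$-classes are $\pm E$, so $E$ is the only negative curve. Hence
$D$ is nef if $\chi\ge1$, and it is not pseudoeffective if $\chi\le0$. Apply
Theorem \ref{main}(a).

(b) The $(-1)$-class $e=k_0L-\ell_0E$ is pseudoeffective, so it is negative on some
curve $C\ne E$. This curve spans a boundary ray of the pseudoeffective cone, and
its $(-1)$-class is given by a positive solution of Pell's equation. Among these
solutions the primitive one has the largest ratio $\ell/k$. So $e$ is the
$(-1)$-class of $C$. By Proposition \ref{negative}, $C$ is of type I if and only if
$k_0$ is odd.

The nef cone of $Y$ is thus spanned by $L$ and $P_0=\ell_0L-2dk_0E$. We have
$P_0\cdot e=0$, $P_0^2=2d$ and
$$
 D=\alpha P_0+\beta e .
$$
So $D$ is nef for $\beta<0$, and it is not pseudoeffective for $\alpha<0$. In the
remaining case this is the Zariski decomposition of $D$, and \eqref{v} gives
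$v=d\alpha^2/4$. Now apply Theorem \ref{main}.
\end{proof}

The proof also shows which of the two alternatives in \cite[Theorem 6.1(b)]{Bau}
holds. The Seshadri curve has class $k_0L$ if $k_0$ is odd, and class $2k_0L$ if
$k_0$ is even.

Let $s(kL,x)$ be the largest $s\ge-1$ such that $kL$ separates $s$-jets at $x$. By
Demailly's characterization of Seshadri constants, Bauer's theorem computes the
limit $\eps=\eps(L)$ of the sequence $s(kL,x)/k$. We can now give its terms.

\begin{corollary}
Let $x$ be a point which is not a centre of symmetry of $kL$. Then
$$
 s(kL,x)=\left\lfloor k\eps-\tfrac32\right\rfloor ,
$$
with one exception. If $2d$ is not a square, $m=k\eps-\frac12+\frac1{2\ell_0}$ is
an integer, and $j(x)=0$ for this $m$, then $s(kL,x)$ is larger by one.
\end{corollary}

\begin{proof}
The bundle $kL$ separates $(m-1)$-jets at $x$ if and only if $h(x)=\chi$. This holds
if $D$ is nef, that is, if $m\le k\eps-\frac12$. If $D$ is not pseudoeffective, then
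$D^2<-1$ by Proposition \ref{negative}(a), so $\chi<0$ and it fails. In the
remaining case $h(x)-\chi=\frac18(\beta^2-1)+j(x)$ by \eqref{v}. Finally,
$\beta=2\ell_0(m+\frac12-k\eps)$, and $\beta=1$ implies $\alpha\geq0$, because
$2k=\alpha\ell_0+\beta k_0$ and $k_0<\ell_0$.
\end{proof}

\begin{remark}
The constant $\frac32$ in Corollary \ref{jets} cannot be lowered. As $\ell_0$ is
prime to $2dk_0$, the equation $\beta=3$ has solutions with $k$ and $m=s+1$
arbitrarily large. For these, $kL$ separates $s$-jets at no point, although
$\eps(kL)=s+\frac32-\frac3{2\ell_0}$. The number $\ell_0>\sqrt{2d}$ is unbounded as
$d$ varies.
\end{remark}

\begin{examples}
(a) Let $d=1$, $k=4$ and $m=5$. Outside the centres of symmetry, exactly one curve
in $|4L|$ has multiplicity at least five at $x$. At a centre of symmetry, Theorem
\ref{centres} gives one curve if $q=0$ and a pencil if $q\ne0$.

(b) Let $d=4$, so that $(k_0,\ell_0)=(1,3)$. For $k=2$ and $m=5$ we get
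$\alpha=\beta=1$, so $h(x)=1+j(x)$. Here fifteen conditions are imposed on sixteen
sections. A dimension count predicts that the rank drops at finitely many points,
but it drops along a curve.

(c) Let $d=2$, let $k$ be even and $m=2k$. Then $h(x)=0$ outside the centres of
symmetry. At a centre of symmetry with $q=0$, Theorem \ref{centres}(c) gives the
value $1+k/2$. So the jump at these points is unbounded.
\end{examples}

\end{document}
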